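# The dimensions of singular automorphic products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that holomorphic Borcherds products of singular weight exist in signature $(l,2)$, $l\ge 3$, exactly when $l\in\{3,4,5,6,8,10,12,14,18,26\}$. This settles a conjecture of Sun, Wang and Williams. The conjecture holds for every $l\ne5$, and it fails for $l=5$, where we construct a product of weight $3/2$. We also show that for odd $l\ge7$ there are no modular forms of singular weight at all.

## 1. Introduction

Let $V$ be a rational quadratic space of signature $(l,2)$ with $l\ge3$. A non-constant holomorphic modular form for an arithmetic subgroup of $\mathrm O^+(V)$ has weight at least $l/2-1$. We call a nonzero form of this weight a *singular form*. All levels and multiplier systems are allowed.

A singular form is *special* if its divisor is a sum of rational quadratic divisors $\beta^\perp$. It is a *singular automorphic product* if it is the Borcherds lift of a weakly holomorphic form with integral principal part. Every such product is special. Borcherds raised the problem of determining these products in [Bo1, §17, Problem 3].

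### Previous results

Put $\mathcal L=\{3,4,6,8,10,12,14,18,26\}$.

- Singular automorphic products exist for every $l\in\mathcal L$, by work of Borcherds, Gritsenko–Nikulin and Scheithauer. See [GN], [S], [WW2].
- Wang and Williams [WW1] proved that special singular forms can exist only for $l\le20$ or $l=26$. They remarked that none appear to exist outside $\mathcal L$.
- Sun, Wang and Williams [SWW] classified the singular automorphic products on lattices $2U\oplus L$ and deduced that $l\in\mathcal L$ in that case. They conjectured [SWW, §1.3] that $l\in\mathcal L$ for arbitrary lattices.
- Li and Wang [LW] proved that there are only finitely many singular automorphic products up to conjugation and scalars.

This leaves open the ten dimensions $l=5,7,9,11,13,15,16,17,19,20$. We decide all of them.

### New results

**Theorem 1.** *For $l\ge3$ the following are equivalent.*

1. *There is a singular automorphic product in signature $(l,2)$.*
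2. *There is a special singular form in signature $(l,2)$.*
3. *$l\in\mathcal L\cup\{5\}$.*

In odd dimension the obstruction does not involve the divisor.

**Theorem 2.** *Let $l\ge 3$. Singular forms exist in signature $(l,2)$ if and only if $l$ is even or $l\in\{3,5\}$.*

The next theorem is the counterexample to the conjecture. Here $\mathbb Z^3(16)$ is the lattice with Gram matrix $16I_3$.

**Theorem 3.** *The lattice $U(2)\oplus U(2)\oplus\mathbb Z^3(16)$ carries a holomorphic Borcherds product of weight $3/2$. Its input is explicit, and all Fourier coefficients of the input are integers.*

### Method

We use an idea from the proof of the Kneser neighbour formula of Müller and Scheithauer [MS, §5]. The Fourier coefficients of a singular form live on the isotropic cone, so they are boundary data. They also form invariants of Weil representations. Applying the Fourier transform therefore gives relations among the boundary data. The paper [MS] treats even unimodular lattices. We use the idea in two ways at arbitrary level.

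In §3 we apply it to the translates of a form indexed by the $p$-neighbours of a lattice of signature $(l,2)$. For odd $l$ this confines the exponents of a boundary value to finitely many square classes.

In §4 we apply it to the first Fourier–Jacobi coefficient, at all cusps of a boundary curve simultaneously. This produces a horoball packing whose density bounds $l$. For lattices $2U\oplus L$, the first Fourier–Jacobi coefficient was used in a related way in [WW2, §3].

Theorem 2 was suggested by the small representations of covers of odd orthogonal groups [BFG], [LS]. We use no results from those papers.

### Results quoted

Let $G=\mathrm{Spin}(V)$ with $l\ge5$.

**(A)** The group $G$ has strong approximation, and every arithmetic subgroup of $G(\mathbb Q)$ is a congruence subgroup [K].

**(B)** There is a topological double cover of $G(\mathbb A)$, split over $G(\mathbb Q)$, whose pullback to a rational long root subgroup $\mathrm{SL}_2$ is the usual metaplectic group [BD, §§4, 10].

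**(C)** Let $f\in M_k(\Gamma_0(4N),\chi)$ be nonzero, with $k\in\frac12+\mathbb Z$. If the nonzero exponents occurring in $f$ lie in finitely many square classes, then $k\in\{\frac12,\frac32\}$. This is Vignéras' theorem [V]; see also [Br].

**(D)** On a hyperbolic surface of finite area, disjoint embedded horoball neighbourhoods of cusps cover at most the fraction $3/\pi$ of the area [Bö].

We also use Borcherds' lifting theorem, recalled in §5.

## 2. Notation

Write $\mathbf e(x)=e^{2\pi ix}$, $q=\mathbf e(\tau)$ and $Q(x)=(x,x)/2$. In §§2–4 we assume $l\ge5$, so that $V$ has Witt index $2$. Put $r=l-2$ and $k=r/2$.

Decompose $V=\mathbb Qh\oplus\mathbb Qh'\oplus V_1$ with $Q(bh+b'h'+x)=Q(x)-bb'$. Fix an even lattice $L_1\subset V_1$ and put $L=\mathbb Zh\oplus\mathbb Zh'\oplus L_1$. The tube domain is a component of
$$\{Z\in V_1\otimes\mathbb C:Q(\operatorname{Im}Z)<0\},$$
embedded in the quadric by $Z\mapsto h'+Z+Q(Z)h$. We write $n(x)$ for the unipotent element acting by $Z\mapsto Z+x$.

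Let $F$ be a singular form, and put $F|\gamma=j(\gamma,Z)^{-k}F(\gamma Z)$ for $\gamma\in\mathrm O^+(V)$. For odd $l$ this is defined up to sign. Arithmetic groups of this type have finite abelianization, so $F^2$ is invariant under a subgroup of finite index in $\mathrm O^+(L)$.

There is a Fourier expansion
$$F(Z)=\sum_\mu c(\mu)\,\mathbf e((\mu,Z)).$$
Its support lies in a lattice of $V_1$ and consists of isotropic vectors [Bo1, §3]. Hence the holomorphic Laplacian of $V_1$ annihilates $F$.

Choose rational coordinates $Z=(\tau,z,\omega)$ with $Q(Z)=Q(z)-\tau\omega$. Here $z\in W\otimes\mathbb C$, and $W$ is positive definite of dimension $r$. Let $[n,\lambda,m]$ denote the vector whose pairing with $Z$ is $n\tau+(\lambda,z)+m\omega$. Vectors in the support satisfy $n,m\ge0$ and $Q(\lambda)=nm$. Thus
$$F=f(\tau)+\sum_{m>0}\phi_m(\tau,z)\,\mathbf e(m\omega).\tag{2.1}$$

Since $F$ is not constant, we may choose the coordinates so that the support contains a vector $[n,0,0]$ with $n>0$. Then $f\ne0$. Some $\phi_m$ is also nonzero, because the support is stable under an arithmetic subgroup of $\mathrm O(V_1)$, and such a group fixes no line.

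A long root subgroup $\mathrm{SL}_2\subset G$ acts by
$$(\tau,z,\omega)\mapsto\Big(\frac{A\tau+B}{C\tau+D},\ \frac z{C\tau+D},\ \omega-\frac{C\,Q(z)}{C\tau+D}\Big),\qquad j=C\tau+D.\tag{2.2}$$
It acts on (2.1) term by term, through the usual slash operators.

## 3. Odd dimensions

For $0\ne\mu\in V_1$, let $\operatorname{ord}_p\mu$ be the largest integer $i$ with $\mu\in p^iL_1\otimes\mathbb Z_p$.

**Proposition 3.1.** *Let $l\ge5$ be odd and let $F$ be a singular form. For all but finitely many primes $p$, the number $\operatorname{ord}_p\mu$ is even for every nonzero $\mu$ in the support of $F$.*

*Proof.* The set $\mathcal F=\{\pm F|\gamma:\gamma\in\mathrm O^+(L)\}$ is finite. We shall show that for almost all $p$
$$\sum_{\mu\in pL_1\otimes\mathbb Z_p}c(\mu)\,\mathbf e((\mu,Z))=\mathrm{const}\cdot F_1(p^2Z)\quad\text{for some }F_1\in\mathcal F.\tag{3.1}$$

This suffices. Indeed, for almost all $p$, formula (3.1) holds for every member of $\mathcal F$, and $\operatorname{ord}_p\ge0$ on all their supports. If $i$ were the least odd value of $\operatorname{ord}_p$ on these supports, then (3.1) would produce the value $i-2$.

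By (A), $F^2$ is invariant under $G(\mathbb Q)\cap K$ for a compact open subgroup $K=\prod_p K_p$ of $G(\mathbb A_f)$ that stabilizes $L$. Discarding finitely many primes, we assume that:

- $p$ is odd and $L\otimes\mathbb Z_p$ is unimodular;
- $K_p$ is the full stabilizer of $L\otimes\mathbb Z_p$;
- the minimum of $\operatorname{ord}_p$ on the support of $F$ is $0$.

**Step 1: forms indexed by the neighbours.** Let $g\in\mathrm{SO}^+(V)$ fix $V_1$ and send $h,h'$ to $w_0=h/p$, $v_0=ph'$. It acts by $Z\mapsto Z/p$. Put
$$L'=gL,\qquad K'=gKg^{-1},\qquad \bar V=L'/pL'.$$
The $p$-neighbours of $L'$ correspond to the isotropic lines of $\bar V$. The line of $v_0$ gives $L$, and the line of $w_0$ gives $g^2L$. In particular, $K_p\cap K_p'$ is the stabilizer in $K'_p$ of the line $\mathbb F_pv_0$.

The square of $F'(Z)=F(pZ)$ is invariant under $G(\mathbb Q)\cap K'$. For $\gamma$ in this group, fix the sign of the operator $|\gamma$ by requiring $F'|\gamma=F'$. This defines a group action on functions.

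The subgroup $G(\mathbb Q)\cap K\cap K'$ acts on $F$ by a character of order at most $2$. Its kernel is a congruence subgroup by (A). Choose a small compact open subgroup $U$ away from $p$ and put
$$\Gamma'=G(\mathbb Q)\cap(U\times K'_p).$$
Then $\Gamma'\cap K_p$ acts on $F$ through a continuous character $K_p\cap K'_p\to\{\pm1\}$. This character is trivial on the stabilizer of the vector $v_0\in\bar V$, because that stabilizer is an extension of the perfect group $\mathrm{Spin}_l(\mathbb F_p)$ by a pro-$p$ group.

By strong approximation, $\Gamma'$ is transitive on the set $\mathcal C$ of nonzero isotropic vectors of $\bar V$. For $v\in\mathcal C$ we may therefore define
$$F_v=F|\gamma,\qquad\text{where }\gamma\in\Gamma'\text{ and }\gamma v=v_0 .$$
We have $F_v|\delta=F_{\delta^{-1}v}$ for $\delta\in\Gamma'$, and $F_{tv_0}=\pm F$ for $t\in\mathbb F_p^\times$. If $\gamma w_0=v_0$ in $\bar V$, then $\gamma g^2L=L$. Hence
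$$F_{w_0}=\mathrm{const}\cdot F_1(p^2Z),\qquad F_1=F|\gamma g^2\in\mathcal F.\tag{3.2}$$

**Step 2: linear relations.** Put $\mathbf e_p(x)=\mathbf e(x/p)$. Let $x\in L_1$ be divisible by a suitable fixed integer prime to $p$. Then $n(x/p)\in\Gamma'$, and translation by $x/p$ fixes $F'$. So $n(x/p)$ acts as this translation, with no extra sign. Such $x$ represent all classes of $L_1/pL_1$.

The vectors $v_x=n(x/p)v_0=v_0+x+Q(x)w_0$ are exactly the $v\in\mathcal C$ with $(v,w_0)=-1$, and $F_{v_x}(Z)=F(Z-x/p)$. For $u\in L_1/pL_1$ we obtain
$$\sum_{x\bmod p}\mathbf e_p((u,x))F_{v_x}=p^l\sum_{\mu\equiv u\ (p)}c(\mu)\,\mathbf e((\mu,Z)).\tag{3.3}$$
The right side vanishes if $Q(u)\ne0$ in $\mathbb F_p$, because the support of $F$ is isotropic. By transitivity of $\Gamma'$ on $\mathcal C$, and after rescaling $w$, it follows that
$$\sum_{v\in\mathcal C,\ (v,w)=t}\mathbf e_p((u,v))F_v=0\qquad(w\in\mathcal C,\ u\perp w,\ Q(u)\ne0,\ t\ne0).\tag{3.4}$$

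**Step 3: an invariant of the Weil representation.** The group $\Gamma'$ acts on the span of the $F_v$ through a finite quotient. Let $P$ be the projection onto the invariants. Then $\bar F=PF_v$ is independent of $v$.

Put $\Phi(v)=F_v-\bar F$ for $v\in\mathcal C$, and $\Phi=0$ on the rest of $\bar V$. Let
$$\hat\Phi(u)=\sum_v\mathbf e_p((u,v))\Phi(v).$$
Applying $1-P$ to (3.4) shows that only vectors $v\perp w$ contribute to $\hat\Phi(u)$. Therefore
$$\hat\Phi(u+w)=\hat\Phi(u)\qquad(w\in\mathcal C,\ u\perp w,\ Q(u)\neq0).$$

Let $u,u'$ be linearly independent with $Q(u)=Q(u')=s\ne0$. The space $\langle u,u'\rangle^\perp$ contains a hyperbolic plane. So there is a vector $y$ with $(y,u)=(y,u')=2s$ and $Q(y)=s$. Now $y-u$ is isotropic and orthogonal to $u$, and likewise for $u'$. Hence $\hat\Phi(u)=\hat\Phi(y)=\hat\Phi(u')$. The case $u'=-u$ follows by passing through a third vector.

Thus $\hat\Phi$ is constant on each quadric $Q=s\neq0$. Its value there is $\Gamma'$-invariant and is killed by $P$, so it is zero.

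We have shown that both $\Phi$ and $\hat\Phi$ are supported on $Q=0$. Consider the Weil representation of $\mathrm{SL}_2(\mathbb F_p)$ on functions on $\bar V$. Upper unipotent matrices act by multiplication by $\mathbf e_p(bQ)$, and the Weyl element acts by a multiple of the Fourier transform. So $\Phi$ is fixed by both unipotent subgroups, and hence by the whole group.

The matrix $\operatorname{diag}(t,t^{-1})$ sends $\Phi(v)$ to $\big(\frac tp\big)^{l+2}\Phi(tv)$. Since $l$ is odd, we get
$$\Phi(tv)=\Big(\frac tp\Big)\Phi(v),\qquad\hat\Phi=\mathrm{const}\cdot\Phi.\tag{3.5}$$

**Step 4: conclusion.** Let $t$ be a non-residue. If $F_{tv_0}=F$, then (3.5) gives $F=\bar F$. All the $F_v$ are then equal, and (3.3) puts the support of $F$ inside $pL_1\otimes\mathbb Z_p$. We excluded this. So $F_{tv_0}=-F$, and (3.5) gives $\bar F=0$. Finally,
$$p\sum_{x\bmod p}F_{v_x}=\sum_{s\in\mathbb F_p}\mathbf e_p(s)\,\hat\Phi(sw_0)=\mathrm{const}\cdot F_{w_0},$$
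where the last equality uses (3.5). Together with (3.2), and (3.3) for $u=0$, this proves (3.1). ∎

**Corollary 3.2.** *There is no singular form for odd $l\ge7$.*

*Proof.* Let $F$ be a singular form with $l\geq5$ odd, and let $f\ne0$ be as in (2.1).

We first identify the multiplier of $f$. Since $\pi_1(G(\mathbb R))=\mathbb Z$, the group $G(\mathbb R)$ has a unique connected double cover. The cover defined by $j^{1/2}$ and the real component of the cover in (B) are both nontrivial over the subgroup (2.2). So they coincide.

The cover in (B) splits over $G(\mathbb Q)$ and over some compact open subgroup of $G(\mathbb A_f)$. Comparing these splittings lifts a congruence subgroup to the real cover. The lifted group acts on $F$ by signs, and by (A) a smaller congruence subgroup acts trivially.

Now restrict to $\mathrm{SL}_2$. The splitting over $\mathrm{SL}_2(\mathbb Q)$ is unique, and two continuous splittings over a compact open subgroup agree on a smaller one. Hence $f$ transforms with the standard theta multiplier under some $\Gamma(N)$ with $4\mid N$. So $f(N\tau)\in M_k(\Gamma_1(N^2))$.

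Choose a nonzero Nebentypus component of $f(N\tau)$. It is a finite linear combination of forms $(f|\gamma)(N\tau)$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Each $f|\gamma$ is the term of index $0$ in $F|\gamma$. Apply Proposition 3.1 to the vectors $[n,0,0]$ in the support of $F|\gamma$. It shows that the nonzero exponents of $f|\gamma$ lie in finitely many square classes. By (C), $k\le3/2$, that is, $l\le5$. ∎

## 4. Special forms and a horoball packing

**Proposition 4.1.** *Suppose that a special singular form exists in signature $(r+2,2)$, where $r\ge3$. Then there is a positive definite even lattice of rank $r$ and level at most $(24/r)^2$.*

Let $F$ be such a form, with $f\ne0$ in (2.1). Multiplying $Q$ and $\omega$ by the same positive rational number, we arrange that the least $m>0$ with $\phi_m\ne0$ is $m=1$. We choose $h,h'$ and $L$ after this rescaling. Write
$$\phi=\phi_1=\sum_{\lambda\in\Sigma}c_\lambda\,q^{Q(\lambda)}\mathbf e((\lambda,z)),\qquad c_\lambda\ne0 .$$

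The divisor of $F$ consists of finitely many orbits under an arithmetic group. So its components have the form $\beta^\perp$ with $\beta=bh+b'h'+\beta_1\in L$ and $0<Q(\beta)\le B_0$, for some constant $B_0$.

**Lemma 4.2.** *Every zero $Z$ of $F$ with $|Q(\operatorname{Im}Z)|>B_0$ lies on a component with $b'=0$. Such a component is the affine hyperplane $(\beta_1,Z)=b$.*

*Proof.* If $b'\neq0$, the equation of $\beta^\perp$ is $Q(Z-\beta_1/b')=Q(\beta)/b'^2$. Write $Z-\beta_1/b'=X+iY$. The imaginary part of the equation gives $(X,Y)=0$, so $Q(X)\ge0$. The real part then gives $|Q(Y)|\le B_0$. ∎

**Lemma 4.3.** *The form $f$ has no zeros in the upper half-plane.*

*Proof.* Suppose that a component $(\beta_1,Z)=b$, with $\beta_1=[n,\lambda,m]$, contains the point $(\tau,0,iT)$. Put $y=\operatorname{Im}\tau$. Then $ny+mT=0$, so
$$B_0\ge Q(\beta_1)=Q(\lambda)+m^2T/y.$$
The number $m$ lies in a fixed discrete subgroup of $\mathbb Q$. If $\tau$ lies in a given compact set and $T$ is large, it follows that $m=0$, and then $\lambda\ne0$.

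For every $\tau$, such a hyperplane contains points $(\tau,z,\omega)$ with $z$ fixed and $\operatorname{Im}\omega\to\infty$. This would force $f=0$.

By Lemma 4.2, therefore, $F(\tau,0,iT)$ has no zeros on the given compact set once $T$ is large. These functions converge locally uniformly to $f$, and Hurwitz's theorem applies. ∎

**Lemma 4.4.** *Suppose that $f=c_0q^a+\cdots$ with $c_0\ne0$ and $a>0$. Then $Q(\lambda-\lambda')\in a\mathbb Z$ for all $\lambda,\lambda'\in\Sigma$.*

*Proof.* Put
$$\rho=[a,0,0],\qquad\mu=[Q(\lambda),\lambda,1],\qquad\alpha=\mu-\rho,\qquad Y_0=-\rho-\mu .$$
Then $Q(\alpha)=a$ and $Q(Y_0)=-a$, and $iY_0$ lies in the tube domain. For $\nu=[n,\xi,m]$ in the support of $F$,
$$(\nu,Y_0)=\begin{cases}n&\text{if }m=0,\\ am+Q(\xi-m\lambda)/m&\text{if }m\ge1.\end{cases}$$
So $(\nu,Y_0)\ge a$, with equality only for $\nu=\rho$ and $\nu=\mu$. As $T\to\infty$ we get, locally uniformly,
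$$e^{2\pi aT}F(Z+iTY_0)\longrightarrow\mathbf e((\rho,Z))\big(c_0+c_\lambda\mathbf e((\alpha,Z))\big).$$
The limit vanishes on a family of hyperplanes $H_j:(\alpha,Z)=b_0+j$, where $j\in\mathbb Z$.

Let $Z_0$ be a point of $H_j$ in the tube domain. By Hurwitz's theorem there are points $Z_T\to Z_0$ with $F(Z_T+iTY_0)=0$. By Lemma 4.2, for large $T$ this zero lies on a component $(\beta_1,Z)=b$. Then $\beta_1$ is orthogonal to $Y_0+T^{-1}\operatorname{Im}Z_T$.

Only finitely many lattice vectors of bounded norm are orthogonal to some vector near the timelike vector $Y_0$. So $\beta_1$ is constant along a sequence $T\to\infty$, and $(\beta_1,Y_0)=0$. The integer $b=(\beta_1,Z_T)$ is then eventually constant too. Hence $Z_0$ lies on this component, and $F(Z_0)=0$.

Thus each $H_j$ is one of the hyperplanes of Lemma 4.2. In particular, $b_0$ is real. The reflection in $H_j$,
$$s_j(Z)=Z-a^{-1}\big((\alpha,Z)-b_0-j\big)\alpha,$$
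preserves the tube domain.

As in [WW1], we have $F\circ s_j=-F$. To see this, note that $F+F\circ s_j$ is killed by the Laplacian, vanishes on $H_j$, and is even in the coordinate normal to $H_j$. If it were nonzero, it would vanish there to some order $d\ge2$. Its Laplacian would then have a nonzero term of order $d-2$.

So $F$ is invariant under $s_1s_0$, which is translation by $\alpha/a$. This means that $(\nu,\alpha)\in a\mathbb Z$ for all $\nu$ in the support. For $\nu=[Q(\lambda'),\lambda',1]$ we have $(\nu,\alpha)=a-Q(\lambda-\lambda')$. ∎

For $x=\gamma\infty\in\mathbb P^1(\mathbb Q)$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$, let $a_x\ge0$ be the leading exponent of $f|\gamma$. Let $\Lambda_x\subset W$ be the discrete group generated by the differences of elements in the support of $\phi|\gamma$. Both depend only on $x$. Lemma 4.4, applied to $F|\gamma$, gives by polarization
$$Q(\Lambda_x)\subset a_x\mathbb Z\qquad\text{if }a_x>0.\tag{4.1}$$
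For $x\ne y$, let $d(x,y)$ be the absolute value of the determinant of primitive integer vectors representing $x$ and $y$. A star denotes the dual lattice.

**Lemma 4.5.** *For $x\ne y$ we have $d(x,y)\Lambda_y^*\subset\Lambda_x$. In particular, every $\Lambda_x$ has rank $r$.*

*Proof.* Replacing $F$ by a translate, we may assume that $x=\infty$ and $y=\delta\infty$, where $\delta=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. Then $d(x,y)=|C|$.

For $w\in\Lambda_y^*$, the substitution $z\mapsto z+w$ multiplies $\phi|\delta$ by a nonzero constant. Put $u=-Cw$. Using $(C\tau+D)^{-1}=A-C\,\delta\tau$, this property becomes
$$q^{Q(u)}\mathbf e((u,z))\,\phi(\tau,z+u\tau+Aw)=\mathrm{const}\cdot\phi(\tau,z).$$
The left side has support $\Sigma+u$. Hence $\Sigma+u=\Sigma$, and $u\in\Lambda_\infty$. The rank statement follows because $\Lambda_y^*$ spans $W$. ∎

*Proof of Proposition 4.1.* Choose a torsion-free subgroup $\Gamma\subset\mathrm{PSL}_2(\mathbb Z)$ of finite index $I$ that fixes $f^4$. Let $w_x$ be the width of the cusp $x$. By Lemma 4.3, the valence formula reads
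$$\sum_{x\in\Gamma\backslash\mathbb P^1(\mathbb Q)}w_xa_x=\frac{kI}{12}=\frac{rI}{24}.\tag{4.2}$$
In particular, infinitely many $x\in\mathbb P^1(\mathbb Q)$ have $a_x>0$. For two distinct such points, put
$$t(x,y)=\frac{d(x,y)^2}{a_xa_y}.$$

By (4.1), the group $\Lambda_x$ with the form $Q_E=Q/a_x$ is an even lattice $E$. Its dual is $E^*=a_x\Lambda_x^*$. For $w\in\Lambda_x^*$, Lemma 4.5 and (4.1) give
$$t(x,y)\,Q_E(a_xw)=Q\big(d(x,y)w\big)/a_y\in\mathbb Z .$$
Hence $t(x,y)E^*\subset E\subset E^*$. So $t(x,y)$ is a positive integer, and the level of $E$ divides it.

Let $t$ be the least of the integers $t(x,y)$. To each $x=\gamma\infty$ with $a_x>0$, attach the open horoball
$$\gamma\{\tau:\operatorname{Im}\tau>1/(a_x\sqrt t)\}.$$
These horoballs are pairwise disjoint. Indeed, if $x=\infty$, the horoball at $y$ has Euclidean diameter $a_y\sqrt t/d(x,y)^2$. This is at most $1/(a_x\sqrt t)$, because $t\le t(x,y)$.

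The family is $\Gamma$-invariant, so it gives disjoint embedded cusp neighbourhoods of areas $w_xa_x\sqrt t$. The quotient surface has area $\pi I/3$. By (D) and (4.2), $\sqrt t\,rI/24\le I$. Thus $t\le(24/r)^2$. ∎

**Corollary 4.6.** *If $l$ is even and a special singular form exists in signature $(l,2)$, then $l\in\mathcal L$.*

*Proof.* All even $l$ with $4\le l\le14$ lie in $\mathcal L$, so assume that $r\ge14$. Let $E$ be the lattice given by Proposition 4.1. Its level is at least $1$, so $r\le24$. Milgram's formula says that
$$\sum_{x\in E^*/E}\mathbf e(Q_E(x))=|E^*/E|^{1/2}\,\mathbf e(r/8).$$
Since $(24/14)^2<3$, the level is at most $2$. The sum is therefore real, and $4\mid r$. If $r=20$, the level is $1$ because $(24/20)^2<2$, and this would force $8\mid r$. So $r$ is $16$ or $24$. ∎

## 5. A singular product in signature (5,2)

### 5.1 Borcherds' lift

Let $(M,Q)$ be an even lattice of signature $(5,2)$. An *input* for $M$ is a weakly holomorphic modular form
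$$g=\sum_{x\in M^*/M}\ \sum_{n\in\mathbb Z-Q(x)}c_g(x,n)q^n\mathfrak e_x$$
of weight $-3/2$ for the Weil representation of $M$.

We regard $c_g(x,n)$ as a function of $x\in M\otimes\mathbb Q$ that vanishes outside $M^*$. With this convention, an input for $M$ is also an input for every sublattice of finite index. Put
$$\operatorname{wt}g=\tfrac12c_g(0,0),\qquad\operatorname{div}g=\sum_{\pm x,\ Q(x)>0}c_g(x,-Q(x))\,x^\perp .$$
If $g$ has integral coefficients, its Borcherds lift is a meromorphic modular form with this weight and this divisor [Bo2, Theorem 13.3].

By theta decomposition, a weakly holomorphic Jacobi form of weight $0$ and rank three index $L_0$ is an input for $2U\oplus L_0$ [G].

### 5.2 A Jacobi form

Write $\zeta=\mathbf e(z)$, and consider the even Jacobi theta functions with doubled elliptic variable:
$$\Theta_2=\sum_{\xi\text{ odd}}q^{\xi^2/8}\zeta^\xi,\qquad\Theta_3=\sum_{\xi\text{ even}}q^{\xi^2/8}\zeta^\xi,\qquad\Theta_4=\sum_{\xi\text{ even}}(-1)^{\xi/2}q^{\xi^2/8}\zeta^\xi .$$
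Put $u_a(\tau,z)=\Theta_a(\tau,z)/\Theta_a(\tau,0)$. The series $2u_2$, $u_3$ and $u_4$ have integral coefficients.

Each $u_a$ satisfies the elliptic transformation law of index $\mathbb Z(4)$. Under the weight $0$ action of this index, the generator $T$ of $\mathrm{SL}_2(\mathbb Z)$ exchanges $u_3,u_4$ and fixes $u_2$. The generator $S$ exchanges $u_2,u_4$ and fixes $u_3$. Therefore the sum over the six permutations
$$\psi(\tau,z_1,z_2,z_3)=\sum_{\{a,b,c\}=\{2,3,4\}}u_a(\tau,z_1)\,u_b(\tau,z_2)\,u_c(\tau,z_3)$$
is a weak Jacobi form of weight $0$ and index $\mathbb Z^3(4)$.

Let $\Xi=\{\xi\in\mathbb Z^3:|\xi|^2\equiv1\bmod8\}$. A vector lies in $\Xi$ exactly when one coordinate is odd and the other two are even and congruent modulo $4$. Put $\varepsilon(\xi)=1$ if those two coordinates are $0\bmod4$, and $\varepsilon(\xi)=-1$ if they are $2\bmod4$. Jacobi's identity $(\Theta_2\Theta_3\Theta_4)(\tau,0)=2\eta^3$ gives
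$$\psi=\eta^{-3}\sum_{\xi\in\Xi}\varepsilon(\xi)\,q^{|\xi|^2/8}\zeta^\xi=\sum_{i=1}^3(\zeta_i+\zeta_i^{-1})+O(q).\tag{5.1}$$
Write $\psi=\sum b(j,\xi)q^j\zeta^\xi$. The coefficients are integers. We set $b(j,\xi)=0$ unless $j\in\mathbb Z$ and $\xi\in\mathbb Z^3$.

### 5.3 An even effective divisor

On $V=\mathrm{Mat}_2(\mathbb Q)\times\mathbb Q^3$, consider the quadratic form of signature $(5,2)$
$$\mathrm N(X,\xi)=|\xi|^2-4\det X.$$
Let $v_1,v_2,v_3$ be the nonzero vectors of $\mathbb F_2^2$, and put
$$R_i=\{X\in\mathrm{Mat}_2(\mathbb Z):Xv_i\equiv0\bmod2\}.$$
We use the following lattices, where $i=1,2,3$.

| lattice | quadratic form | dual lattice | isometry type |
|---|---|---|---|
| $M_0=\mathrm{Mat}_2(\mathbb Z)\times4\mathbb Z^3$ | $\mathrm N/4$ | $\mathrm{Mat}_2(\mathbb Z)\times\frac12\mathbb Z^3$ | $2U\oplus\mathbb Z^3(8)$ |
| $M_i=R_i\times4\mathbb Z^3$ | $\mathrm N/8$ | $R_i\times\mathbb Z^3$ | $2U\oplus\mathbb Z^3(4)$ |
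| $M=\{2x:x\in M_0\}$ | $\mathrm N/8$ | $\mathrm{Mat}_2(\mathbb Z)\times\frac12\mathbb Z^3$ | $2U(2)\oplus\mathbb Z^3(16)$ |

The form $\psi$ gives an input $\Psi_i$ for each $M_i$. Since $M\subset M_i$, the combination $\Psi=\Psi_1+\Psi_2-\Psi_3$ is an input for $M$. Its coefficients are
$$c_\Psi((X,\xi),n)=\sigma(X)\,b\big(n+|\xi|^2/8,\ \xi\big),\qquad\sigma=\mathbf 1_{R_1}+\mathbf 1_{R_2}-\mathbf 1_{R_3}.\tag{5.2}$$
A matrix of even determinant lies in exactly one $R_i$ or in all three. A matrix of odd determinant lies in none. Hence
$$\sigma(X)=\pm1\ \text{ if $\det X$ is even},\qquad\sigma(X)=0\ \text{ if $\det X$ is odd}.\tag{5.3}$$

The square $\psi^2$ is an input for $M_0$. Here $c_{\psi^2}((X,\xi),n)$ is the coefficient of $q^{n+|\xi|^2/4}\zeta^{2\xi}$ in $\psi^2$. By (5.1), $\operatorname{wt}\Psi=0$ and $\operatorname{wt}\psi^2=3$.

**Lemma 5.1.** *Every multiplicity of $\mathcal D=\operatorname{div}\psi^2+\operatorname{div}\Psi$ is even and non-negative.*

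*Proof.* We have $\eta^{-3}=q^{-1/8}(1+O(q))$. So $\operatorname{div}\Psi$ is supported on the vectors $(X,\xi)$ with $\mathrm N(X,\xi)=1$ and $\xi\in\Xi$, and has multiplicity $\sigma(X)\varepsilon(\xi)$ there. For these vectors $\det X$ is even.

Next,
$$\psi^2=q^{-1/4}(1+O(q))\sum_{\xi',\xi''\in\Xi}\varepsilon(\xi')\varepsilon(\xi'')\,q^{(|\xi'+\xi''|^2+|\xi'-\xi''|^2)/16}\,\zeta^{\xi'+\xi''}.$$
A term contributes to the principal part only if $|\xi'-\xi''|^2<4$. This number is even, so there are two cases.

If $\xi'=\xi''$, we get multiplicity $1$ on the vectors with $\mathrm N(X,\xi)=1$ and $\xi\in\Xi$. Their multiplicity in $\mathcal D$ is $1+\sigma(X)\varepsilon(\xi)$, which is $0$ or $2$ by (5.3).

If $|\xi'-\xi''|^2=2$, we get vectors with $\mathrm N=\frac12$. Now $\xi'$ and $\xi''$ agree in one coordinate and differ by $\pm1$ in the other two. The common coordinate must be even, and it determines $\varepsilon$. So $\varepsilon(\xi')\varepsilon(\xi'')=1$. The ordered pairs $(\xi',\xi'')$ and $(\xi'',\xi')$ contribute equally, so these multiplicities are also even and non-negative. ∎

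### 5.4 An integral input with divisor $\mathcal D/2$

The inputs $\psi^2$ and $\Psi$ belong to different scalings of $\mathrm N$. The next lemma lets us combine them. Slash operators include the Weil representation, and subgroups of $\mathrm{SL}_2(\mathbb Z)$ stand for their metaplectic preimages.

**Lemma 5.2.** *Let $g$ be a weakly holomorphic form of weight $-3/2$ on $\Gamma^0(2)$ for the Weil representation of $M_0$. Then there is an input $J(g)$ for $M$ with*
$$c_{J(g)}(x,n)=2c_g(x/2,n/2)+c_{g|S}(x,2n)\qquad\big(n\in\mathbb Z-\mathrm N(x)/8\big).\tag{5.4}$$
*It has the same weight and divisor as the input $\operatorname{Tr}g=g+g|T+g|S$ for $M_0$.*

*Proof.* We have $M^*/M=M_0^*/2M_0$. Put
$$\tilde g(\tau)=\sum_{y\in M_0^*/M_0}g_y(2\tau)\,\mathfrak e_{2y}.$$
Since $g|T^2=g$, we have $\tilde g|T=\tilde g$. The element $S$ acts by the normalized finite Fourier transform, and $|M^*/M|=2^7|M_0^*/M_0|$. Therefore
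$$(\tilde g|S)_x(\tau)=2^{-7/2}\,2^{3/2}\,(g|S)_x(\tau/2)=\tfrac14(g|S)_x(\tau/2).$$
Since $g|S$ is $T$-invariant, $\tilde g|S$ is $T^2$-invariant. The centre fixes $\tilde g$ because it fixes $g$. The centre, $T$ and $ST^2S^{-1}$ generate $\Gamma_0(2)$, so this group fixes $\tilde g$.

Hence
$$J(g)=2\big(\tilde g+\tilde g|S+\tilde g|ST\big)$$
is an input for $M$. The sum $\tilde g|S+\tilde g|ST$ is twice the $T$-invariant part of $\tilde g|S$, which gives (5.4).

Put $Q_0=\mathrm N/4$. Then
$$c_{J(g)}(x,-\mathrm N(x)/8)=2c_g\big(x/2,-Q_0(x/2)\big)+c_{g|S}\big(x,-Q_0(x)\big),$$
$$c_{\operatorname{Tr}g}(x,-Q_0(x))=2c_g\big(x,-Q_0(x)\big)+c_{g|S}\big(x,-Q_0(x)\big).$$
Summing over the positive rational multiples of $x$ shows that the divisors agree. Taking $x=0$ shows that the weights agree. ∎

*Proof of Theorem 3.* We construct two inputs for $M$ with integral coefficients.

First take
$$g=\psi\cdot u_4(z_1)\big(u_2(z_2)u_3(z_3)+u_3(z_2)u_2(z_3)\big).$$
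This is a Jacobi form of weight $0$ and index $\mathbb Z^3(8)$ for $\Gamma^0(2)$, the stabilizer of $u_4$. We have $\operatorname{Tr}g=\psi^2$, and both $2g$ and $2g|S$ have integral coefficients. So
$$P_1=2\big(J(g)+\Psi\big)$$
has integral coefficients, and $\operatorname{wt}P_1=6$, $\operatorname{div}P_1=2\mathcal D$.

Next, $\operatorname{Tr}\psi^2=3\psi^2$. So
$$P_2=\tfrac12\big(J(\psi^2)+3\Psi\big)$$
satisfies $\operatorname{wt}P_2=\frac92$ and $\operatorname{div}P_2=\frac32\mathcal D$.

We check that $P_2$ has integral coefficients. Let $x=(X,\xi)\in M^*$ and $n\in\mathbb Z-\mathrm N(x)/8$. Put $j=n+|\xi|^2/8$, so that $j\equiv\frac12\det X\bmod1$. Formula (5.4) and the congruence $\psi(\tau,z)^2\equiv\psi(2\tau,2z)\bmod2$ give
$$c_{J(\psi^2)}(x,n)\equiv c_{\psi^2}(x,2n)\equiv b(j,\xi)\pmod2 .$$
By (5.2), the coefficient of $2P_2$ is therefore congruent to $(1+\sigma(X))\,b(j,\xi)$ modulo $2$. If $\det X$ is even, the first factor is even by (5.3). If $\det X$ is odd, then $j\notin\mathbb Z$ and the second factor is zero.

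Thus $P_1-P_2$ is an input for $M\cong2U(2)\oplus\mathbb Z^3(16)$ with integral coefficients. Its Borcherds lift has weight $6-\frac92=\frac32$ and divisor $\mathcal D/2$. By Lemma 5.1, it is holomorphic. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* The implication (1)⇒(2) follows from Borcherds' description of the divisor. The implication (2)⇒(3) is Corollary 3.2 for odd $l$ and Corollary 4.6 for even $l$.

For (3)⇒(1), the case $l=5$ is Theorem 3. For $l=3$, take the products of weight $1/2$ in [GN] or [OS]. For $l=4,6,8,10,12,14,18,26$, take the twisted denominator functions of the fake monster algebra for the cycle shapes
$$1^123^1,\quad1^211^2,\quad1^37^3,\quad1^45^4,\quad1^42^24^4,\quad1^63^6,\quad1^82^8,\quad1^{24}.$$
These are singular automorphic products [Bo1], [S], [WW2]. ∎

*Proof of Theorem 2.* Corollary 3.2 excludes odd $l\ge7$, and Theorem 1 gives existence for $l=3,4,5$.

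For even $l\ge6$, write $l-2=4i+6j$ with $i,j\ge0$. The affine denominator function of the root system $A_4^i\oplus A_2^{3j}$ is a holomorphic Jacobi form of weight $l/2-1$, with trivial character and index of rank $l-2$ [GSZ]. Its additive lift [G] has this function as its first Fourier–Jacobi coefficient. The lift is therefore a nonzero form of singular weight. ∎
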